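# Every smooth damping gives almost 1/t decay on tori and partially rectangular domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that damped waves on $\mathbb T^d$ decay at rate $t^{-1+\varepsilon}$ for every nonzero smooth damping $W\ge0$, in every dimension and with no condition on how $W$ vanishes. The same holds on partially rectangular domains, such as the Bunimovich stadium, when $W$ is positive on the non-rectangular part. This answers questions of Burq–Hitrik (2007) and Anantharaman–Léautaud (2014). For $W\in C^\beta$, $\beta>0$, we obtain every decay exponent below $(\beta+2)/(\beta+4)$.

## 1. Introduction

Consider
$$\partial_t^2v-\Delta v+W(x)\,\partial_tv=0,\qquad (v,\partial_tv)|_{t=0}=(v_0,v_1),$$
where $W\ge 0$ is continuous on $\overline\Omega$ and not identically zero. We work in two settings.

- **(T)** $\Omega=\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$.
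- **(D)** $\Omega\subset\mathbb R^d$ is a bounded connected open set with Dirichlet conditions. It contains an open rectangular box $B$, and $W>0$ on $\overline{\Omega\setminus B}$.

Setting (D) includes the case $\Omega=B$ and the partially rectangular domains of [BH]. We say that the waves *decay with exponent $\alpha$* if
$$\|\nabla v(t)\|_{L^2}+\|\partial_tv(t)\|_{L^2}\le Ct^{-\alpha}\big(\|\Delta v_0\|_{L^2}+\|v_1\|_{H^1}\big),\qquad t>0,$$
for all data in the domain of the generator.

### Previous results

The exponent $1/2$ always holds [BH, AL]. Deng [Dg] recently improved the rate to $o(t^{-1/2})$ for bounded dampings on $\mathbb T^2$. No exponent above $1$ is possible on the torus if a geodesic avoids $\operatorname{supp}W$ [AL].

Without geometric control, the known exponents above $1/2$ require structural assumptions.

- Burq and Hitrik [BH] obtained all $\alpha<1$ for a class of smooth dampings that depend on one variable near their zero set and satisfy sign conditions on their derivatives.
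- On $\mathbb T^2$, Anantharaman and Léautaud [AL] obtained $\alpha=1/(1+4\gamma)$ for sufficiently regular $W$ with $|\nabla W|\le CW^{1-\gamma}$ and $\gamma$ small. Kleinhenz [K3] improved this to $(1+\gamma)/(1+2\gamma)$ under an additional bound on $\nabla^2W$.
- For $W=(|x_1|-1)_+^\beta$ the exact exponent is $(\beta+2)/(\beta+3)$ [K1, DK]. Other prescribed shapes and vanishing rates are treated in [LL, S, DKP].
- Without the gradient condition, Kleinhenz [K2] obtained all $\alpha<4/5$ for a class of smooth dampings on $\mathbb T^2$ depending on one variable.

To my knowledge, no exponent above $1/2$ was known for general smooth $W$, even on $\mathbb T^2$. Burq and Hitrik [BH, after Theorem 1.2] asked whether all $\alpha<1$ are attained for a general smooth damping. Anantharaman and Léautaud [AL, §2C, Question 5] asked for an analogue of their theorem in dimension $d\ge3$. They also left open the case of dampings vanishing like $e^{-1/x}\sin^2(1/x)$.

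### New results

Write $C^\beta=C^{j,\theta}$, where $\beta=j+\theta$, $j\ge0$ is an integer and $0<\theta\le1$.

**Theorem 1.** *Let $d\ge1$ and $\beta>0$. Assume $W\in C^\beta(\mathbb T^d)$ in setting (T), or $W|_{\overline B}\in C^\beta(\overline B)$ in setting (D). For every $\varepsilon>0$ and all large $\lambda$,*
$$\|(-\Delta-\lambda^2+i\lambda W)^{-1}\|_{L^2\to L^2}\le C_\varepsilon\lambda^{\frac2{\beta+2}+\varepsilon}.\tag{1}$$
*The waves decay with every exponent $\alpha<\frac{\beta+2}{\beta+4}$.*

**Corollary 2.** *If $W$ is smooth, the waves decay with every exponent $\alpha<1$.*

This answers the questions above. The range $\alpha<1$ is optimal, since $\alpha=1$ fails for some smooth dampings (§2.4). For finite $\beta$ we do not claim optimality. By Theorem 1 and [K1], the supremum of the exponents valid for all $C^\beta$ dampings on $\mathbb T^d$, $d\ge2$, lies between $\frac{\beta+2}{\beta+4}$ and $\frac{\beta+2}{\beta+3}$.

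### Method

The starting point is Dencker's treatment of systems $hD_t+iK^w(t,x,hD_x)$ with $K\ge0$ [De, §§5–6]. He replaces conditions on derivatives of $K$ by a condition on the set of times, along each bicharacteristic, at which $K$ is small. A second microlocalization then freezes $K$ on small cells of phase space and leaves a problem in $t$ alone.

We use this idea to remove the derivative conditions on $W$. We decompose the damped Schrödinger evolution into wave packets of width $\lambda^{-1/(\beta+2)}$. Along each bicharacteristic, we sort time intervals by the size of the frozen damping.

The frozen size does not detect zeros of $W$ inside a cell, so two further ingredients are needed: an uncertainty principle for algebraic hypersurfaces (§4), and an induction on time scales (§5). No theorem of [De] is used.

### Results used without proof

**(F1) Observability** [J, Ko, AM]. On $\mathbb T^d$, or on a box with Dirichlet conditions, let $\omega$ be a nonempty open set. There are $t_0,C>0$ such that $\|f\|^2\le C\int_0^{t_0}\|e^{it\Delta}f\|_{L^2(\omega)}^2dt$ for all $f\in L^2$.

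**(F2) Resolvent criterion** [BT; AL, Proposition 2.4]. Suppose that $W^{1/2}$ annihilates no eigenfunction of $\Delta$, as holds here by interior analyticity. Then the waves decay with exponent $\alpha>0$ if and only if the left side of (1) is $O(\lambda^{1/\alpha-1})$ as $\lambda\to\infty$.

**(F3) Holmgren's theorem** [Hö, Theorem 8.6.8]. Let $I$ be an open interval. A distributional solution of $\partial_t\Psi=i\Delta\Psi$ on $I\times\mathbb R^d$ that vanishes on $I\times(\text{a ball})$ is zero.

**(F4)** [Hö, Theorem 2.3.3]. If $p$ is smooth, a distribution of order at most $j$ supported in $\{p=0\}$ is annihilated by $p^{j+1}$.

By (F2), it suffices to prove (1).

## 2. Reduction to a comparison theorem

Unlabelled norms are $L^2$ norms or operator norms. Put $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\|f\|_*=\sup_{|x|\le1}|f(x)|$.

**Definition.** A continuous function $V:\mathbb R^d\to[0,\infty)$ is *admissible*, with constants $N\in\mathbb N$ and $C_0$, if the following holds. For all $y\in\mathbb R^d$ and $0<r\le1$, the function $U(x)=r^2V(y+rx)$ satisfies
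$$C_0^{-1}\langle x\rangle^{-N}|p(x)|\le\frac{1+U(x)}{1+\|U\|_*}\le C_0\langle x\rangle^N,\qquad x\in\mathbb R^d,\tag{2}$$
for some polynomial $p=p_{y,r}$ with $\deg p\le N$ and $\|p\|_*=1$.

The rescaling $V\mapsto r^2V(r\,\cdot)$, $r\le1$, preserves admissibility and its constants.

Let $\Gamma\subset\mathbb R^d$ be any lattice and let $V$ be admissible and $\Gamma$-periodic. On $L^2(\mathbb R^d/\Gamma)$ put
$$\psi(t)=e^{t(i\Delta-V)}\psi_0,\qquad u(t)=e^{-it\Delta}\psi(t).\tag{3}$$
Then $u'(t)=-e^{-it\Delta}V\psi(t)$ and $\frac d{dt}\|\psi\|^2=-2\|V^{1/2}\psi\|^2$.

Our main estimate says that $V$ cannot deflect a solution much without absorbing it.

**Theorem 3.** *Suppose $V\le\Lambda$, where $\Lambda\ge2$, and $\|\psi_0\|\le1$. For every $\varepsilon>0$ and $0\le s\le t\le s+1$,*
$$\|u(t)-u(s)\|^2\le C\Lambda^\varepsilon\int_s^t\big(\|V^{1/2}\psi(t')\|^2+\Lambda^{-3}\big)\,dt',$$
*where $C$ depends only on $d,N,C_0,\varepsilon$.*

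The Cauchy–Schwarz inequality gives this with $\Lambda$ in place of $\Lambda^\varepsilon$. We prove Theorem 3 in §§3–5. First we deduce Theorem 1.

### 2.1. Hölder dampings are admissible

In setting (T), lift $W$ to $\mathbb R^d$. When $\Omega=B$, extend $W$ to $\mathbb R^d$ by repeated even reflection in the faces.

**Lemma 4.** *For $0<\ell\le1$, the function $V(x)=\ell^{-\beta}W(\ell x)$ is admissible, with constants independent of $\ell$.*

*Proof.* Fix $y$ and $r$. In the torus case, Taylor's formula gives a polynomial $q$ of degree less than $\beta$ with $|U(x)-q(x)|\le C|x|^\beta$. Hence $1+\|U\|_*\asymp1+\|q\|_*$, and (2) holds with $p=q/\|q\|_*$, or with $p=1$ if $q=0$.

In the box case, the $x$-space is tiled by reflected boxes with sides at least $2c/\ell$. Let $B_0$ be a closed tile containing $0$, and let $f:\mathbb R^d\to B_0$ be the folding map. Then $U=U\circ f$ and $|f(x)|\le|x|$. Taylor's formula in $B_0$ gives
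$$|U(x)-q(f(x))|\le C|x|^\beta.$$
The set $B_0\cap\{|x|\le1\}$ contains a ball of fixed radius, so again $1+\|U\|_*\asymp1+\|q\|_*$. The upper bound in (2) follows. For the lower bound, take $p=1$ if $q=0$, and otherwise argue as follows.

In each coordinate direction take the reflection in a face of $B_0$ nearest to $0$. These reflections generate $2^d$ involutions $\iota$. Put
$$q_\iota=\frac{q\circ\iota}{\|q\circ\iota\|_*},\qquad p=\frac{\prod_\iota q_\iota}{\|\prod_\iota q_\iota\|_*}.$$
The last denominator is bounded below by compactness, since the degrees are bounded.

If $|x|\le c/\ell$, then $f(x)=\iota(x)$ for some $\iota$. For this $\iota$ we have $|\iota(0)|\le2|x|$, so $\|q\|_*\le C\langle x\rangle^\beta\|q\circ\iota\|_*$. Therefore
$$\|q\|_*|p(x)|\le C\langle x\rangle^{(2^d+1)\beta}|q(f(x))|\le C\langle x\rangle^{(2^d+2)\beta}(1+U(x)).$$
If $|x|>c/\ell$, then $1+\|U\|_*\le C\ell^{-\beta}\le C\langle x\rangle^\beta$. Since $|p(x)|\le C\langle x\rangle^{2^d\beta}$, the lower bound in (2) holds in both cases for $N\ge(2^d+2)\beta$. ∎

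### 2.2. Proof of (1) on tori and boxes

We compare the damped and undamped evolutions, as in Haraux's classical argument [Ha]. Let $0<\varepsilon<1$, $\|\psi_0\|=1$ and $\psi(t)=e^{t(i\Delta-\lambda W)}\psi_0$. Take $t_0$ from (F1), for an open set on which $W$ has a positive lower bound. Put
$$\mathcal D=\lambda\int_0^{t_0}\|W^{1/2}\psi\|^2dt=\tfrac12\big(1-\|\psi(t_0)\|^2\big).$$
On a box, odd reflection turns $\psi$ into a periodic solution with the evenly reflected damping.

Set $\ell=\lambda^{-1/(\beta+2)}$. The function $\ell^{d/2}\psi(\ell^2t,\ell x)$ has the form (3) with $V(x)=\ell^{-\beta}W(\ell x)$. Apply Theorem 3, with $\Lambda=(2+\sup W)\lambda$, on $O(\ell^{-2})$ consecutive intervals. Summing by Cauchy–Schwarz gives
$$\sup_{0\le t\le t_0}\|\psi(t)-e^{it\Delta}\psi_0\|^2\le C\lambda^\varepsilon\ell^{-2}\big(\mathcal D+\ell^{-2}\lambda^{-3}\big).$$
By (F1) and $\ell^{-2}\le\lambda$,
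$$1\le C\int_0^{t_0}\|W^{1/2}e^{it\Delta}\psi_0\|^2dt\le C\lambda^\varepsilon\ell^{-2}\mathcal D+C\lambda^{\varepsilon-1}.$$
For large $\lambda$ we obtain $\|e^{t_0(i\Delta-\lambda W)}\|^2\le1-c\ell^2\lambda^{-\varepsilon}$. Hence, for every $E\in\mathbb R$,
$$\|(-\Delta-E-i\lambda W)^{-1}\|\le\int_0^\infty\|e^{t(i\Delta-\lambda W)}\|\,dt\le C\lambda^\varepsilon\ell^{-2}.$$
Taking adjoints and $E=\lambda^2$ proves (1).

### 2.3. Proof of (1) in setting (D)

We cut off to the box, as in [BH]. Since $\Omega$ is connected, $W\not\equiv0$ on $B$. Let $P=-\Delta-\lambda^2+i\lambda W$, and let $\mathcal R$ be the inverse of its Dirichlet realization on $B$. By §2.2,
$$\|\mathcal R\|\le A:=C\lambda^{\frac2{\beta+2}+\varepsilon},$$
and we may assume $A\ge1$. The identity $\|(\lambda W)^{1/2}\mathcal R^*f\|^2=|\operatorname{Im}\langle f,\mathcal R^*f\rangle|$ gives $\|\mathcal R(\lambda W)^{1/2}\|^2\le A$.

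Let $v\in H_0^1(\Omega)$ and $Pv=f\in L^2(\Omega)$. Taking imaginary parts gives $\lambda\|W^{1/2}v\|^2\le\|f\|\|v\|$.

Choose $\chi\in C^\infty(\mathbb R^d)$ equal to $0$ near $\overline{\Omega\setminus B}$ and to $1$ near $\{W=0\}$. Choose a real smooth $\chi_1$ equal to $1$ on $\operatorname{supp}\nabla\chi$ and to $0$ near $\{W=0\}$. Pairing the equation with $\chi_1^2v$ gives
$$\|\chi_1\nabla v\|^2+\|\chi_1v\|^2\le C\lambda^2\|W^{1/2}v\|^2+C\|f\|\|v\|\le C\lambda\|f\|\|v\|.$$
Thus $[\Delta,\chi]v=(\lambda W)^{1/2}g$ with $\|g\|^2\le C\|f\|\|v\|$.

Since $\chi v\in H_0^1(B)$, we have $\chi v=\mathcal R(\chi f-(\lambda W)^{1/2}g)$. Also $\|(1-\chi)v\|^2\le C\|f\|\|v\|$. Therefore
$$\|v\|\le CA\|f\|+C(A\|f\|\|v\|)^{1/2},$$
so $\|v\|\le CA\|f\|$. The Fredholm alternative gives (1). This proves Theorem 1, given Theorem 3.

### 2.4. The exponent 1 can fail

On $\mathbb T^d$, $d\ge2$, let $W=W(x_1)$ be smooth with zero set $\{|x_1|\le1\}$. Put $E_0=\pi^2/4$, $\lambda_j^2=j^2+E_0$ and $f=\cos(\pi x_1/2)\mathbf 1_{|x_1|\le1}$.

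If $\alpha=1$ held, then (F2), applied to $fe^{ijx_2}$, would give solutions $g_j(x_1)$ of
$$-g_j''-E_0g_j+i\lambda_jWg_j=f$$
that are bounded in $L^2$. Pairing with $g_j$ shows that they are bounded in $H^1$ and that $\int W|g_j|^2\to0$. A weak limit $g$ lies in $H_0^1(-1,1)$ and solves $-g''-E_0g=f$ on $(-1,1)$. Pairing with the Dirichlet eigenfunction $f$ gives $\|f\|=0$, a contradiction.

## 3. Wave packets

From now on $V,\psi,u$ are as in (3). No constant depends on $\Gamma$.

For $z=(y,\eta)\in\mathbb R^{2d}$ let $\pi(z)f(x)=e^{i\eta\cdot x}f(x-y)$. For $\phi\in\mathcal S(\mathbb R^d)$ with $\|\phi\|=1$ and $v\in\mathcal S'$, set
$$T_\phi v(z)=(2\pi)^{-d/2}\langle v,\pi(z)\phi\rangle.$$
By Plancherel's theorem, $T_\phi:L^2(\mathbb R^d)\to L^2(\mathbb R^{2d})$ is an isometry. We use the standard identities
$$\langle v,f\rangle=\int_{\mathbb R^{2d}} T_\phi v\,\overline{T_\phi f}\,dz\qquad(v\in\mathcal S',\ f\in\mathcal S),\tag{4}$$
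$$e^{it\Delta}\pi(y,\eta)=e^{-it|\eta|^2}\pi(y+2t\eta,\eta)e^{it\Delta}.\tag{5}$$

Let $X=(\mathbb R^d/\Gamma)\times\mathbb R^d$. If $v\in L^2(\mathbb R^d/\Gamma)$, then $|T_\phi v|$ is a bounded function on $X$. Plancherel's theorem in $\eta$ gives $\int_X|T_\phi v|^2=\|v\|^2$. Convolutions below are taken on $\mathbb R^{2d}$, with functions on $X$ lifted periodically.

Let $\varphi(x)=\pi^{-d/4}e^{-|x|^2/2}$. For an interval $J=[a,a+\rho]\subset[0,1]$ define
$$\phi_J=e^{-ia\Delta}\big[\rho^{-d/4}\varphi(\cdot/\sqrt\rho)\big],\qquad F_J(t,z)=T_{\phi_J}u(t)(z),$$
$$k_J(t,z)=\rho^{-1}+\sup\{V(x):|x-y-2t\eta|\le\sqrt\rho\}.$$
Thus $k_J$ is the frozen damping along the bicharacteristic issued from $z$. We omit the subscript when $J=[0,1]$.

**Rescaling.** The function $\tilde\psi(t,x)=\rho^{d/4}\psi(a+\rho t,\sqrt\rho\,x)$ has the form (3), with the admissible potential $\tilde V=\rho V(\sqrt\rho\,\cdot)$. It satisfies $\int_0^1\|\tilde V^{1/2}\tilde\psi\|^2dt=\int_J\|V^{1/2}\psi\|^2dt$. The linear map
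$$L_J(y,\eta)=\big(\rho^{-1/2}(y+2a\eta),\ \rho^{1/2}\eta\big)$$
has determinant one, and (5) gives
$$\tilde F(t,L_Jz)=c(z)F_J(a+\rho t,z),\qquad \tilde k(t,L_Jz)=\rho\,k_J(a+\rho t,z),$$
with $|c(z)|=1$. Lemmas 5 and 7 therefore need only be proved for $J=[0,1]$.

**Lemma 5.** *With $C=C(d,N,C_0)$,*
$$\int_X\int_J\frac{|\partial_tF_J|^2}{k_J}\,dt\,dz\le C\int_J\|V^{1/2}\psi\|^2dt.$$

*Proof.* Let $J=[0,1]$ and $\varphi_t=e^{it\Delta}\varphi$. By (5),
$$|\partial_tF(t,y,\eta)|=|T_{\varphi_t}(V\psi(t))(y+2t\eta,\eta)|.$$
Translate $y$, use Plancherel's theorem in $\eta$, and apply the upper bound in (2):
$$\int_X\frac{|\partial_tF|^2}{k}\,dz=\int_{\mathbb R^d/\Gamma}\int_{\mathbb R^d}\frac{|(V\psi(t))(y+x)|^2}{1+\|V(y+\cdot)\|_*}|\varphi_t(x)|^2dx\,dy\le C_0\|V^{1/2}\psi(t)\|^2\int\langle x\rangle^N|\varphi_t|^2dx.$$
The last integral is bounded for $0\le t\le1$. ∎

## 4. An uncertainty principle

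**Lemma 6.** *Let $r=\binom{N_1+d}{d}$ and $m=N_1r+1$. Let $t_1,\dots,t_m$ be distinct real numbers, and let $p_1,\dots,p_m$ be nonzero polynomials on $\mathbb R^d$ of degree at most $N_1$. If $v\in\mathcal S'$ and $p_ie^{it_i\Delta}v=0$ for all $i$, then $v=0$.*

*Proof.* On the $r$-dimensional space of complex polynomials of degree at most $N_1$, consider the linear map
$$\mathcal A(t):p\longmapsto e^{-it\Delta}p\,e^{it\Delta}v=p(x-2it\nabla)v.$$
It takes values in the span of the finitely many distributions $x^\alpha\partial^\gamma v$ with $|\alpha|+|\gamma|\le N_1$. In fixed bases, its entries are polynomials in $t$ of degree at most $N_1$.

Each $r\times r$ minor has degree at most $N_1r$ and vanishes at $t_1,\dots,t_m$, so it vanishes identically. Hence $\mathcal A$ has a nonzero kernel over the field $\mathbb C(t)$. Clearing denominators gives a nonzero polynomial $S(t,x)$ with
$$S(t,\cdot)\,e^{it\Delta}v=0\qquad\text{for all }t\in\mathbb R.$$
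Thus $e^{it\Delta}v$ vanishes on a nonempty open subset of space-time. By (F3), $v=0$. ∎

We now make this quantitative. Fix an integer $K\ge2$. Let $\nu(z)=c\langle z\rangle^{-K-2d-1}$ be normalized to have integral one on $\mathbb R^{2d}$, and put $\nu_J=\nu\circ L_J$. For an interval $I\subset J$ write
$$\omega_{J,I}(z)=\sup_{s,t\in I}|F_J(t,z)-F_J(s,z)|.$$

**Lemma 7.** *There is an integer $m=m(d,N,K)$ with the following property. For each integer $b\ge2m$ there is $C_1=C_1(d,N,C_0,K,b)$ such that, for every solution (3) and every $J=[a,a+\rho]\subset[0,1]$, there is a function $e_J\ge0$ on $X$ satisfying (i) and (ii).*

*(i) $\int_Xe_J\le\int_J\|V^{1/2}\psi\|^2dt$.*

*(ii) Divide $J$ into $b$ equal intervals. If at least $2m$ of these intervals $I$ satisfy $\int_Ik_J(t,z)\,dt\ge C_1$, then*
$$|F_J(a,z)|^2\le\tfrac14\big(\nu_J*|F_J(a,\cdot)|^2\big)(z)+C_1\big(\nu_J*\omega_{J,J}^2\big)(z)+C_1e_J(z).\tag{6}$$

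*Proof.* Let $J=[0,1]$.

*Choice of $e$.* Fix a nonzero function $\chi\ge0$ in $C_c^\infty(\mathbb R^d)$. Let $\chi_1,\chi_2,\dots$ enumerate the rational translates of its rational dilates, normalized in $L^2$. By mollification, a distribution vanishes on an open set if it annihilates every $\chi_l$ supported in that set. Define
$$\Theta(t,y,\eta)=\sum_{l\ge1}2^{-l}\Big(\inf_{x\in\operatorname{supp}\chi_l}V(y+2t\eta+x)\Big)\,|T_{\chi_l}\psi(t)(y+2t\eta,\eta)|^2$$
and $e=\int_0^1\Theta\,dt$. Translating $y$ and using Plancherel's theorem gives $\int_X\Theta(t,z)\,dz\le\|V^{1/2}\psi(t)\|^2$. This proves (i).

*Choice of $m$.* The expression $\mathcal N(f)=\|\nu^{-1/2}T_\varphi f\|_{L^2(\mathbb R^{2d})}$ is a continuous norm on $\mathcal S$. By (4),
$$|\langle v,f\rangle|\le\|\nu^{1/2}T_\varphi v\|_{L^2(\mathbb R^{2d})}\,\mathcal N(f).\tag{7}$$
The operators $e^{-it\Delta}$, $0\le t\le1$, are equicontinuous on $\mathcal S$. So there is $K_1=K_1(d,K)$ such that, whenever $|\langle v,f\rangle|\le\mathcal N(f)$ for all $f$, the distributions $e^{it\Delta}v$, $0\le t\le1$, have order at most $K_1$. Take $m$ from Lemma 6 with $N_1=N(K_1+1)$.

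*A nonzero limit.* Suppose that (ii) fails with $C_1=j$ for every $j\in\mathbb N$. We obtain lattices, potentials $V_j$, solutions $\psi_j$ and points $z_j=(y_j,\eta_j)$ at which the hypothesis of (ii) holds but (6) fails. In the rest of this proof, the subscript $j$ marks the objects attached to $\psi_j$.

Put $v_j(t)=\pi(z_j)^{-1}u_j(t)$. Multiply $\psi_j$ by a constant so that $\|\nu^{1/2}T_\varphi v_j(0)\|=1$. Failure of (6) implies
$$(2\pi)^{-d}|\langle v_j(0),\varphi\rangle|^2>\tfrac14+j\sup_{0\le t\le 1}\|\nu^{1/2}T_\varphi(v_j(t)-v_j(0))\|^2+j\,e_j(z_j).$$
The left side is bounded by (7). Hence $e_j(z_j)\to0$, and the supremum tends to zero.

By (7), a subsequence of $v_j(0)$ converges in $\mathcal S'$ to some $v$ with $|\langle v,f\rangle|\le\mathcal N(f)$. The last display shows that $v\ne0$. By (7) again,
$$\langle v_j(s_j),e^{-is_j\Delta}\chi_l\rangle\longrightarrow\langle e^{is\Delta}v,\chi_l\rangle\qquad\text{whenever }s_j\to s\text{ in }[0,1].\tag{8}$$

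*Choice of times.* Among the $2m$ intervals in the hypothesis, choose $m$ pairwise disjoint closed ones $I_1,\dots,I_m$. After passing to a subsequence, they do not depend on $j$.

The integral of $k_j(\cdot,z_j)$ over $\{t\in I_i:k_j(t,z_j)\ge j/2\}$ is at least $j/2$. So there is $t_{ij}\in I_i$ with
$$k_j(t_{ij},z_j)\ge\frac j2,\qquad\frac{\Theta_j(t_{ij},z_j)}{k_j(t_{ij},z_j)}\le\frac{2e_j(z_j)}j\longrightarrow0.\tag{9}$$
Let $p_{ij}$ be the polynomial in (2) for $V_j$, with centre $y_j+2t_{ij}\eta_j$ and $r=1$. Along a further subsequence, $t_{ij}\to t_i$ and $p_{ij}\to p_i$. The $t_i$ are distinct, and $\|p_i\|_*=1$.

*The contradiction.* Suppose $\chi_l$ is supported in $\{p_i\ne0\}$. By the lower bound in (2) and the first part of (9), there is $c_{il}>0$ such that, for large $j$,
$$\inf_{x\in\operatorname{supp}\chi_l}V_j(y_j+2t_{ij}\eta_j+x)\ge c_{il}\,k_j(t_{ij},z_j).$$
The second part of (9), together with (5), gives $\langle v_j(t_{ij}),e^{-it_{ij}\Delta}\chi_l\rangle\to0$. By (8), $\langle e^{it_i\Delta}v,\chi_l\rangle=0$.

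Thus $e^{it_i\Delta}v$ is supported in $\{p_i=0\}$. By (F4) it is annihilated by $p_i^{K_1+1}$. Lemma 6 gives $v=0$, a contradiction. ∎

## 5. Induction on time scales

Fix $0<\varepsilon<1$. Choose an integer $K$, then $m$ from Lemma 7, and then an integer $b$, so that
$$\varepsilon(K-2d-1)\ge4N,\qquad b^\varepsilon\ge2m.\tag{10}$$
All constants in this section, including the exponents $C$ in $n^C$, depend only on $d,N,C_0,\varepsilon$. Logarithms are to base 2.

**Proposition 8.** *Let $V\le\Lambda$, $\Lambda\ge2$ and $\|\psi_0\|\le1$. Let $n=b^h\le b\Lambda$, where $h\ge1$ is an integer. Let $\mu$ be a finite nonatomic measure on $[0,1]$ with*
$$d\mu\ge\|V^{1/2}\psi\|^2dt,\qquad\bar\mu:=\mu([0,1])\ge\Lambda^{-4}.$$
*Suppose that $\kappa\ge1$ and that $\|u(t)-u(s)\|^2\le\kappa\,\mu([s,t])$ for all $[s,t]\subset[0,1]$ of length at most $1/n$. Then, for a constant $C_*\ge1$,*
$$\|u(1)-u(0)\|^2\le\big(C_*n^\varepsilon(\log\Lambda)^4\kappa+n^{C_*}\Lambda^\varepsilon\big)\bar\mu.$$

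*Proof.* Consider the tree of $b$-adic subintervals of $[0,1]$ of length at least $1/n$. It has at most $2n$ members. Its *leaves* are the intervals of length $1/n$. Below, $J$ ranges over the tree and $I$ over the leaves.

**Step 1. A maximal estimate.** We claim that, for $I\subset J$,
$$\int_X\omega_{J,I}^2\le C(\log\Lambda)^2\kappa\,\mu(I).\tag{11}$$
This is the Rademacher–Menshov argument. Bisect $I$ repeatedly into intervals of equal $\mu$-measure, for $\lceil\log\Lambda\rceil$ generations. Summing over the intervals $[s,t]$ of any one generation, the hypothesis gives
$$\sum_{[s,t]}\int_X|F_J(t,z)-F_J(s,z)|^2dz\le\kappa\,\mu(I).$$
For the intervals $I'$ of the last generation, Cauchy–Schwarz in $t$ gives
$$\sum_{I'}\int_X\omega_{J,I'}^2\le\sum_{I'}|I'|\int_{I'}\|V\psi\|^2dt\le\sum_{I'}|I'|\Lambda\mu(I')\le\mu(I).$$
Every point of $I$ is reached from the left endpoint of $I$ by crossing at most one interval of each generation, followed by part of one interval $I'$. The triangle inequality in $L^2(X)$ gives (11).

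**Step 2. Local norms.** Let $w(z)=cR^{-2d}(1+|z|/R)^{-K}$ be normalized to have integral one. For $v\in L^2(\mathbb R^d/\Gamma)$ define the finite quantities
$$\|v\|_{J,z}^2=\big(w*|T_{\phi_J}v|^2\big)(z),\qquad\|v\|_z=\|v\|_{[0,1],z}.$$
Then $\int_X\|v\|_z^2dz=\|v\|^2$. We claim that if $R=n^{C_2}$ with $C_2$ large, then
$$\nu_J*w\le2w,\qquad\|v\|_z\le2\|v\|_{J,z}.\tag{12}$$

For the first inequality, use $w(z-z')\le(1+|z'|/R)^Kw(z)$ and $\|L_J^{-1}\|\le4\sqrt n$. They give
$$\frac{\nu_J*w}{w}\le\int\nu(z')\big(1+4\sqrt n\,|z'|/R\big)^Kdz'.$$
The right side tends to $1$ as $R/\sqrt n\to\infty$.

For the second inequality, (4) shows that $T_\varphi v$ is obtained from $T_{\phi_J}v$ by applying the integral operator $T_\varphi T_{\phi_J}^*$. This operator is a contraction on $L^2(\mathbb R^{2d})$. Each Schwartz seminorm of $\phi_J$ is bounded by a power of $n$, so its kernel has modulus
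$$(2\pi)^{-d/2}|T_\varphi\phi_J(z'-z'')|\le n^C\langle z'-z''\rangle^{-K-2d-1}.$$
Conjugation by $w(z-\cdot)^{1/2}$ multiplies the kernel by $1+O(R^{-1}\langle z'-z''\rangle^{K/2})$. By Schur's test, the conjugated operator has norm at most $1+n^C/R$. This proves (12).

Fix such an $R$. We record the bounds
$$w(z)\le n^C\langle z\rangle^{-K},\qquad\frac{k_J(t,z')}{k(t,z)}+\frac{k(t,z)}{k_J(t,z')}\le n^C\langle z-z'\rangle^N\quad(t\in J).\tag{13}$$
The second follows from the upper bound in (2), used with $r=1$ and $r=|J|^{1/2}$.

**Step 3. Heavy and light leaves.** For $J=[a,a+\rho]$ put
$$G_J=\int_J\frac{|\partial_tF_J|^2}{k_J}\,dt+e_J+\Lambda^{-4}|F_J(a,\cdot)|^2.$$
Define two functions on $X$:
$$Q=\sum_J\langle\cdot\rangle^{-2d-1}*G_J,\qquad H=\sum_J\sum_{I\subset J}w*\omega_{J,I}^2.$$
Each leaf lies in $h+1\le C\log\Lambda$ members of the tree. Lemma 5, Lemma 7(i) and (11) therefore give
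$$\int_XQ\le Cn\bar\mu,\qquad\int_XH\le C(\log\Lambda)^3\kappa\bar\mu.\tag{14}$$
Put $n_*=b(h+1)n^\varepsilon$. We shall prove that, for every $z$,
$$\|u(1)-u(0)\|_z^2\le Cn_*H(z)+n^C\Lambda^\varepsilon Q(z).\tag{15}$$
Integrating over $X$ and using (14) then proves the proposition.

Fix $z$. Call a leaf $I$ *heavy* if $\int_Ik(t,z)\,dt\ge\Lambda^\varepsilon$, and *light* otherwise. For a light leaf $I\subset J$, Cauchy–Schwarz and (13) give
$$\omega_{J,I}(z')^2\le G_J(z')\int_Ik_J(t,z')\,dt\le n^C\Lambda^\varepsilon\langle z-z'\rangle^NG_J(z').$$
Since $K\ge N+2d+1$, it follows that $(w*\omega_{J,I}^2)(z)\le n^C\Lambda^\varepsilon Q(z)$.

Let $Y\subset J$ be an interval that is a union of leaves, at most $n_*$ of them heavy. We have $\omega_{J,Y}\le\sum_{I\subset Y}\omega_{J,I}$. Applying Cauchy–Schwarz separately to the heavy and light leaves gives
$$(w*\omega_{J,Y}^2)(z)\le2n_*H(z)+n^C\Lambda^\varepsilon Q(z).\tag{16}$$

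**Step 4. Counting heavy leaves.** Call a non-leaf $J$ *branching* if at least $2m$ of its $b$ children contain a heavy leaf. If a member of the tree contains no branching interval, itself included, then by (10) it contains at most $(2m)^h\le n^\varepsilon$ heavy leaves.

If there is no branching interval, (15) follows from (16) with $Y=J=[0,1]$.

Otherwise, consider the branching intervals that are minimal under inclusion. They have disjoint interiors. Let $J=[a,a+\rho]$ be the leftmost one. None of its $b$ children contains a branching interval. The part of $[0,1]$ to the left of $J$ is a union of at most $bh$ members of the tree, and none of these contains a branching interval. Hence $[0,a+\rho]$ contains at most $n_*$ heavy leaves. Two applications of (16) give
$$\|u(a)-u(0)\|_z^2+(w*\omega_{J,J}^2)(z)\le4n_*H(z)+n^C\Lambda^\varepsilon Q(z).\tag{17}$$

**Step 5. The solution is small at a branching interval.** By (13), each child $J'$ of $J$ that contains a heavy leaf satisfies
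$$\int_{J'}k_J(t,z')\,dt\ge n^{-C}\Lambda^\varepsilon\langle z-z'\rangle^{-N}.$$
There are at least $2m$ such children. So (6) holds at $z'$, except possibly when $\langle z-z'\rangle^N\ge n^{-C}\Lambda^\varepsilon$. At these exceptional points, (10) and (13) give
$$w(z-z')\le n^C\Lambda^{-4}\langle z-z'\rangle^{-2d-1}.$$
They therefore contribute at most $n^CQ(z)$ to $\|u(a)\|_{J,z}^2$.

At the remaining points, multiply (6) by $w(z-z')$ and integrate in $z'$. Using $\nu_J*w\le2w$, we obtain
$$\|u(a)\|_{J,z}^2\le\tfrac12\|u(a)\|_{J,z}^2+2C_1(w*\omega_{J,J}^2)(z)+n^CQ(z).$$
Absorb the first term on the right. The second inequality in (12), together with (17), now gives
$$\|u(0)\|_z^2\le Cn_*H(z)+n^C\Lambda^\varepsilon Q(z).$$

Finally, take $J=[a,a+\rho]$ to be the rightmost minimal branching interval. Then $[a,1]$ contains at most $n_*$ heavy leaves, and the same argument gives the same bound for $\|u(1)\|_z^2$. This proves (15). ∎

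**Proof of Theorem 3.** Let $d\mu=(\|V^{1/2}\psi\|^2+\Lambda^{-3})\,dt$ on $[0,\infty)$. For $0<\tau\le1$, let $\kappa(\tau)$ be the least number $\ge1$ such that
$$\|u(t)-u(s)\|^2\le\kappa(\tau)\,\mu([s,t])\qquad\text{whenever }0\le s\le t\le s+\tau.$$
Since $\|u'\|^2\le\Lambda\|V^{1/2}\psi\|^2$, we have $\kappa(\tau)\le\max(1,\Lambda\tau)$. In particular $\kappa(\tau)=1$ for $\tau\le1/\Lambda$.

An interval whose length lies between $1/\Lambda$ and $\tau$ has $\mu$-measure at least $\Lambda^{-4}$. Rescale it to $[0,1]$ as in §3, transporting $\mu$. The rescaled potential is admissible and at most $\Lambda$, and norms of increments of $u$ are unchanged. Proposition 8 gives
$$\kappa(\tau)\le C_*n^\varepsilon(\log\Lambda)^4\,\kappa(\tau/n)+n^{C_*}\Lambda^\varepsilon,\qquad0<\tau\le1.$$

Fix an integer $j\ge C_*/\varepsilon$, independent of $\Lambda$. Let $n$ be the least power of $b$ with $n^j\ge\Lambda$, so that $b\le n\le b\Lambda^{1/j}$. Then $\kappa(n^{-j})=1$, and $j$ iterations give
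$$\kappa(1)\le(j+1)\big(C_*n^\varepsilon(\log\Lambda)^4\big)^jn^{C_*}\Lambda^\varepsilon\le C\Lambda^{3\varepsilon}(\log\Lambda)^{4j}\le C\Lambda^{4\varepsilon}.$$
Since $\varepsilon$ is arbitrary, Theorem 3 follows, and with it Theorem 1 and Corollary 2. ∎
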